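\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathfrak M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\Om}{\overline{\Omega}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ch}{\operatorname{ch}}
\numberwithin{equation}{section}
\begin{document}
\title[Betti numbers of $U(r)$ instanton moduli spaces]
{Betti numbers of $U(r)$ instanton moduli spaces on rational elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
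\maketitle

\section{Introduction}

Minahan, Nemeschansky, Vafa and Warner [MNVW] predicted that the Euler characteristics of $U(r)$ instanton moduli spaces on a rational elliptic surface are generated by the partition function $Z_r(\tau,m)$ of $r$ E-strings, where $m\in E_8\otimes\C$. These functions are determined by three conditions.
\begin{enumerate}
\item[(E1)] $\eta^{12r}Z_r$ is a polynomial in $E_2$ of total weight $6r-2$, whose coefficients are weak Jacobi forms of index $r$ for the lattice $E_8$.
\item[(E2)] $\partial Z_r/\partial E_2=\frac1{24}\sum_{k=1}^{r-1}k(r-k)Z_kZ_{r-k}$.
\item[(E3)] $q^{r/2}Z_r=r^{-3}+O(q^r)$.
\end{enumerate}
Yoshioka [Y1] proved the prediction for $r=2$. We prove it for every $r$. We deduce it from a closed formula for the intersection Betti numbers of the moduli spaces, smooth or singular.

Let $\pi:X\to\mathbb P^1$ be a rational elliptic surface with a section, and let $f$ be a fiber. As in [Y1], the fibers are assumed irreducible and the polarization is general and close to $f$ (see section 2.1). Let $M(\gamma)$ be the moduli space of Gieseker semi-stable sheaves with Chern character $\gamma$ of rank $r>0$. We put
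\[
I_\gamma(y):=y^{-\dim M(\gamma)}\sum_i\dim IH^i(M(\gamma),\Q)\,y^i
\]
if $M(\gamma)$ contains a stable sheaf, and $I_\gamma:=0$ otherwise. Multiple covers are included by setting
\begin{equation}\label{eq:cover}
\Om(\gamma):=\sum_{k\mid\gamma}\frac{I_{\gamma/k}(y_k)}{k\,(y_k-y_k^{-1})},\qquad y_k:=-(-y)^k .
\end{equation}
If $(c_1,f)=0$, let $\lambda$ be the image of $c_1$ in $f^\perp/\Z f=E_8$, and let $n=-\ch_2$. Summing over these $\gamma$ modulo $\otimes\,\cO(f)$, we define
\begin{align*}
\widetilde W&=\sum_{r>0}\widetilde W_rQ^r:=\sum_\gamma\Om(\gamma)\,Q^rq^{n-r/2}e(\lambda\cdot m),\\
\widetilde Z_r&:=\frac{(-1)^{r-1}}r\lim_{y\to1}(y-y^{-1})\widetilde W_r .
\end{align*}
We show that $\widetilde W$ is the unique power series without constant term such that
\begin{equation}\label{eq:closed}
\sum_{k\ge0}G_k\,Q^k\,\vartheta\Bigl(kz-\frac{\widetilde W}{2\pi i}\Bigr)=0,\qquad y=e(z/2),
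\end{equation}
where $\vartheta$ is the odd Jacobi theta function and $G_k$ is the finite sum of theta quotients \eqref{eq:G}. Each individual $I_\gamma$, with arbitrary $c_1$, can be read off from $\widetilde W$. Moreover, $\widetilde W$ is the Floquet exponent of van Diejen's elliptic difference operator (Theorem \ref{thm:1}). Finally, the $\widetilde W_r$ are quasi-Jacobi forms satisfying a refinement of (E2), and $\widetilde Z_r=Z_r$ for all $r$ (Theorem \ref{thm:2}).

Section 1 solves a residue problem on an elliptic curve. Section 2 prepares the generating series of sheaves and proves their invariance under Fourier--Mukai transforms. In section 3 we move the polarization from a ruling of $X$ to $f$, as was done in rank 2 in [Y1] and [G]. The point is that the product of all the wall-crossing factors solves the residue problem of section 1.

The closest earlier work in higher rank is that of Klemm, Manschot and Wotschke [KMW], who carried out this wall-crossing for $r\le3$ and compared the result with mirror symmetry. Alexandrov [A] derived formulas in all ranks on Hirzebruch and del Pezzo surfaces from a modular anomaly predicted by physics. For the anomaly equation of Gromov--Witten invariants of $X$ see [HST] and [OP], and for its conjectural refinement see [HKP]. We make no use of Gromov--Witten theory. The operator of van Diejen [vD] was proposed as the quantum curve of the E-string in [CHKSW], and \eqref{eq:closed} has the shape of a limit of the blowup equations proposed in [GHKSW]. Our bookkeeping of walls follows Joyce [J] and Kontsevich--Soibelman [KS], and is close to the scattering diagram of Bousseau [Bo]. The use of conditions at mirror-image points to study elliptic difference operators is familiar from Chalykh [C] and Rains [R].

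\medskip
{\it Notation.}
We write $e(x)=\exp(2\pi ix)$, $q=e(\tau)$, $y=e(z/2)$, $\Lambda=\Z+\Z\tau$, and $m^2=\sum m_i^2$ for $m\in\C^8$. The lattice $E_8$ consists of the vectors of $\Z^8\cup(\Z+\frac12)^8$ with even coordinate sum. As usual $\eta$ is Dedekind's function and $E_2=1-24q-\cdots$ is the Eisenstein series. We set
\begin{align*}
\vartheta(x)&:=q^{1/8}\bigl(e(\tfrac x2)-e(-\tfrac x2)\bigr)\prod_{k>0}(1-q^k)(1-e(x)q^k)(1-e(-x)q^k),\\
\theta_\omega(x)&:=\sum_{k\in\Z+n/2}q^{k^2/2}e\bigl(k(x+\tfrac b2)\bigr)\qquad\text{for }\omega=\tfrac12(n\tau+b)\in\tfrac12\Lambda,
\end{align*}
and $E_1:=\vartheta'/(2\pi i\,\vartheta)$. Note that $\vartheta'(0)=2\pi i\eta^3$. For $j\ge1$, let
\[
h_{j,\omega}:=\frac{\prod_{i=1}^8\prod_{k=1}^j\theta_\omega\bigl(m_i+(\frac{j+1}2-k)z\bigr)}
{2\,\eta^{6j+3}\,\vartheta(jz)\prod_{k=1}^{j-1}\vartheta(kz)^2}.
\]
This depends only on $\omega$ modulo $\Lambda$. Let $\Pi=\{0,\frac12,\frac\tau2,\frac{1+\tau}2\}$. We define
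\begin{equation}\label{eq:G}
G_k:=\sum_{\mathcal S}\ \prod_{(j,\omega)\in\mathcal S}\frac{\eta^3h_{j,\omega}}{\vartheta(jz)}
\prod_{\{(j,\omega),(j',\omega')\}\subset\mathcal S}
\left(\frac{\theta_{\omega''}((j-j')z/2)}{\theta_{\omega''}((j+j')z/2)}\right)^2 .
\end{equation}
Here $\mathcal S$ runs over the subsets of $\Z_{>0}\times\Pi$ with $\sum_{(j,\omega)\in\mathcal S}j=k$, the second product is over two-element subsets, and $\omega''=\omega+\omega'+\frac{1+\tau}2$. In particular $G_0=1$.

Meromorphic functions of $(\tau,z,m)$ are identified with their expansions in fractional powers of $q$ and $y^{-1}$, valid for $|y|>1$ and $\im\tau\gg0$.

\section{Preliminaries}

In this section $z\notin\Q\Lambda$. We fix $\delta\in\Q$ and a root of unity $v$, and define a character $\kappa=(\delta,v)$ of $\frac12\Lambda$ by
\[
\kappa\bigl(\tfrac12(n\tau+b)\bigr):=v^ne(-b\delta/2).
\]
Let $N$ be the order of $\kappa|_\Lambda$. For a series $b$ in $Q$, let $[b]_N$ be the sum of its terms of degree divisible by $N$.

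\begin{defn}
A $\kappa$-solution is a pair $(\psi,W)$, where $\psi=1+\sum_{r>0}\psi_r(x)Q^r$ has meromorphic coefficients and $W\in Q^N\C[[Q^N]]$, with the following properties.
\begin{enumerate}
\item[(R)] The poles of each $\psi_r$ are simple and lie among the points $\omega-jz/2$, with $\omega\in\frac12\Lambda$ and $j\ge1$, and
\[
-2\pi i\Res_{x=\omega-jz/2}\psi=h_{j,\omega}\,(\kappa(\omega)Q)^j\,\psi(\omega+jz/2).
\]
\item[(B)] $\psi(x+1,Q)=\psi(x,\kappa(1)Q)$ and $\psi(x+\tau,Q)=e^W\psi(x,\kappa(\tau)Q)$.
\end{enumerate}
\end{defn}

We recall Kronecker's function. For $\epsilon\in\Q$ and $\xi=e(\zeta)$, put
\[
K_\epsilon(x,\xi):=e(\epsilon x)\frac{\eta^3\,\vartheta(x-\zeta+\epsilon\tau)}{\vartheta(x)\,\vartheta(\zeta-\epsilon\tau)}.
\]
It has multipliers $e(\epsilon)$ and $\xi$ under $x\mapsto x+1$ and $x\mapsto x+\tau$. Its poles are simple and lie on $\Lambda$, with residue $-1/2\pi i$ at $0$. It follows that
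\begin{equation}\label{eq:kron}
K_\epsilon(x,\xi)=\sum_{d\in\Z+\epsilon}\frac{e(dx)}{\xi q^{-d}-1}\qquad(-\im\tau<\im x<0),
\end{equation}
and that the Fourier series for $0<\im x<\im\tau$ is obtained by adding $\sum_{d\in\Z+\epsilon}e(dx)$.

Given $W$, let $\mathcal K(x)$ be the operator on $\C[[Q]]$ which multiplies $Q^r$ by $K_{-\delta r}(x,v^{2r}e^W)$, where the term $d=0$ of \eqref{eq:kron} is subtracted if $N\mid r$. For $p=(j,\omega)\in\Z_{>0}\times\Pi$ we put $x_p^\pm:=\omega\pm jz/2$. Consider the equations
\begin{equation}\label{eq:system}
\begin{split}
b_p&=h_p\,(\kappa(\omega)Q)^j\Bigl(1+\sum_{p'}\mathcal K(x_p^+-x_{p'}^-)\,b_{p'}\Bigr),\\
e^W&=1+\sum_p[b_p]_N .
\end{split}
\end{equation}
They determine series $b_p=O(Q^j)$ and $W$, one power of $Q$ at a time. We denote this $W$ by $W^\kappa(Q;\tau,z,m)$. Its coefficients are polynomials in the $h_p$ and in values of the $K_\epsilon$ and their $\xi$-derivatives (with the subtraction above), so they are meromorphic in $(\tau,z,m)$.

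\begin{lem}\label{lem:unique}
A $\kappa$-solution exists. Every $\kappa$-solution has $W=W^\kappa$, and $\psi$ is unique up to a factor in $1+Q^N\C[[Q^N]]$.
\end{lem}

\begin{proof}
Put $\psi=1+\sum_p\mathcal K(x-x_p^-)b_p$. The second equation of \eqref{eq:system} gives (B). The first gives (R) for $\omega\in\Pi$, and (B) extends it to all $\omega$.

Suppose that two solutions $(\psi,W)$ and $(\psi^*,W^*)$ agree modulo $Q^r$. Then $\varphi=\psi^*_r-\psi_r$ is entire, and
\[
\varphi(x+1)=\kappa(1)^r\varphi(x),\qquad\varphi(x+\tau)=\kappa(\tau)^r\varphi(x)+W^*_r-W_r .
\]
So $\varphi'$ is bounded, hence constant, and the first relation shows that $\varphi$ is constant. If $N\nmid r$, then $\varphi=0$. If $N\mid r$, then $W_r^*=W_r$, and we replace $\psi^*$ by $(1-\varphi Q^r)\psi^*$. Induction on $r$ finishes the proof.
\end{proof}

When $\kappa$ is trivial, we write $W=\sum W_rQ^r$ for $W^\kappa$.

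\begin{lem}\label{lem:closed}
$W$ is the unique series without constant term which satisfies \eqref{eq:closed}. Moreover $W_r(z+1)=(-1)^rW_r(z)$.
\end{lem}

\begin{proof}
We may assume $m$ general, so that $W_1=\sum_{\omega\in\Pi}h_{1,\omega}\ne0$. Since $\sum b_p/(e^W-1)=1$, the first equation of \eqref{eq:system} says that the nonzero vector $(b_p)$ is killed by the matrix
\[
\bigl(\delta_{pp'}-h_pQ^jK_0(x_p^+-x_{p'}^-,e^W)\bigr)_{p,p'} .
\]
Row $p$ differs from that of the identity by $O(Q^{j-1})$. Hence the determinant converges $Q$-adically, and it vanishes. We expand it in principal minors and apply Frobenius' formula [F]
\[
\det\frac{\vartheta(s_k-t_l+w)}{\vartheta(s_k-t_l)\vartheta(w)}
=\frac{\vartheta(w+\sum(s_k-t_k))}{\vartheta(w)}\cdot
\frac{\prod_{k<l}\vartheta(s_k-s_l)\vartheta(t_l-t_k)}{\prod_{k,l}\vartheta(s_k-t_l)}
\]
with $w=-W/2\pi i$. For $\omega\in\frac12\Lambda$, the product $\vartheta(x+\omega)\vartheta(x-\omega)$ is a constant multiple of $\theta_{\omega+(1+\tau)/2}(x)^2$. This gives \eqref{eq:closed}. The coefficient of $Q^r$ in that equation is $-\eta^3W_r$ plus a polynomial in $W_1,\dots,W_{r-1}$, whence the uniqueness.

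The shift $z\mapsto z+1$ permutes the summands of $G_k$: it replaces $(j,\omega)$ by $(j,\omega+\frac12)$ for even $j$. So its effect on \eqref{eq:closed} is that of $Q\mapsto-Q$.
\end{proof}

\begin{lem}\label{lem:S}
Let $u:=-e((m^2-z^2)/2\tau)$ and $\kappa'(\omega/\tau):=\kappa(\omega)$. Then, with $W^\kappa=W^\kappa(Q;\tau,z,m)$,
\[
W^{\kappa'}\Bigl(u^{-1}Q\,e^{zW^\kappa/\tau};-\frac1\tau,\frac z\tau,\frac m\tau\Bigr)=\frac1\tau W^\kappa .
\]
\end{lem}

\begin{proof}
Under $(\tau,x)\mapsto(-1/\tau,x/\tau)$, the function $\eta$ acquires the factor $\sqrt{-i\tau}$, and $\vartheta$ acquires $-i\sqrt{-i\tau}\,e(x^2/2\tau)$. Likewise $\theta_{\omega/\tau}$ becomes $\sqrt{-i\tau}\,e(x^2/2\tau)\theta_\omega$, up to a fourth root of unity. Since
\[
8\sum_{k=1}^j\bigl(\tfrac{j+1}2-k\bigr)^2-j^2-2\sum_{k=1}^{j-1}k^2=-j,
\]
we get $h_{j,\omega/\tau}(-1/\tau,z/\tau,m/\tau)=\tau^{-1}u^jh_{j,\omega}(\tau,z,m)$.

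Let $(\psi,W^\kappa)$ be a $\kappa$-solution, and put $\psi^*(x)=e^{-xW^\kappa}\psi(\tau x)$. It satisfies (B) for the periods $1,-1/\tau$, the character $\kappa'$ and the exponent $W^\kappa/\tau$. At $x=(\omega-jz/2)/\tau$ we have
\[
-2\pi i\Res\psi^*=\tau^{-1}h_{j,\omega}\bigl(\kappa(\omega)Qe^{zW^\kappa/\tau}\bigr)^j\,\psi^*\bigl((\omega+jz/2)/\tau\bigr).
\]
This is (R) in the variable $u^{-1}Qe^{zW^\kappa/\tau}$. The change of variable commutes with multiplication by $N$-th roots of unity, so Lemma \ref{lem:unique} applies.
\end{proof}

Up to a gauge transformation, the operator of van Diejen is
\[
(\mathcal D\psi)(x):=\psi(x-z)+QV_0(x)\psi(x)+Q^2V_1(x)\psi(x+z),
\]
where
\begin{align*}
V_0(x)&:=\sum_{\omega\in\Pi}h_{1,\omega}\bigl(E_1(x-\omega-\tfrac z2)-E_1(x-\omega+\tfrac z2)\bigr),\\
V_1(x)&:=\frac{\prod_{i=1}^8\theta_0(m_i+x+\frac z2)\,\theta_0(m_i-x-\frac z2)}{\eta^{12}\,\vartheta(2x)\,\vartheta(2x+z)^2\,\vartheta(2x+2z)} .
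\end{align*}

\begin{lem}\label{lem:vD}
There is a series $\psi=1+O(Q)$ with meromorphic $1$-periodic coefficients such that $\mathcal D\psi/\psi$ and $\psi(x+\tau)/\psi(x)$ do not depend on $x$. For every such series, $\psi(x+\tau)=e^W\psi(x)$.
\end{lem}

\begin{proof}
The functions $V_0,V_1$ are elliptic, $V_0$ is even, and $V_1(-z-x)=V_1(x)$. Translation of $x$ by $\omega\in\frac12\Lambda$ replaces $\theta_0$ by $\theta_\omega$ in $V_1$. Let $(\psi,W)$ be a solution for trivial $\kappa$. We claim that $\mathcal D\psi$ satisfies (R).

Fix $\omega$ and write $h_j=h_{j,\omega}$. Let $[k]$ denote the point $\omega+kz/2$, or evaluation there, and use the local coordinate $\varepsilon=-2\pi i(x-[k])$. The polar parts of $V_0$ are $\mp h_1/\varepsilon$ at $[\pm1]$, and $V_0$ has the same constant term $c$ at both points. The polar parts of $V_1$ at $[0],[-1],[-2]$ are $-h_2/\varepsilon$, $-h_1^2/\varepsilon^2$, $h_2/\varepsilon$. For $j\ge1$ we have
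\[
h_{j+2}=h_jV_1[j]=h_jV_1[-j-2].
\]
It follows that the poles of the three terms of $\mathcal D\psi$ cancel at $[0]$ and $[1]$. It also follows that for $j\ge2$ the pole at $[-j]$ is simple, with coefficient
\[
Q^j\bigl(Q^2h_{j+2}\psi[j+2]+Qh_jV_0[j]\psi[j]+h_j\psi[j-2]\bigr)=h_jQ^j(\mathcal D\psi)[j].
\]
At $[-1]$ the double poles cancel. Let $\psi_*$ be the constant term of $\psi$ at $[-1]$, and $\psi'$ its $\varepsilon$-derivative at $[1]$. The coefficient of $1/\varepsilon$ in $\mathcal D\psi$ at $[-1]$ is
\[
Q^3h_3\psi[3]+Qh_1\psi_*+Q^2h_1c\,\psi[1]-Q^2h_1^2\psi'=h_1Q(\mathcal D\psi)[1].
\]
This proves the claim. By Lemma \ref{lem:unique}, $\mathcal D\psi/\psi$ is constant in $x$.

Suppose two series as in the statement agree modulo $Q^r$. The difference of their $r$-th coefficients has a derivative with periods $1,\tau,z$, so this derivative is constant. The difference is $1$-periodic, so it is constant too, and can be removed by rescaling. Thus $\psi$ is unique up to a scalar series.
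\end{proof}

\section{Moduli of sheaves on rational elliptic surfaces}

\subsection{The invariants}
The surface $X$ is a blow-up of $\mathbb P^2$ with exceptional curves $C_0,\dots,C_8$, and $K_X=-f$. Let $H$ be the class of a line and $g:=H-C_0$. Then $g$ is the fiber class of a ruling $X\to\Sigma_1\to\mathbb P^1$, and $g+sf$ is ample for $s>0$. For a class $\gamma$ of rank $r$ we set
\[
a:=(c_1,g),\qquad d:=(c_1,f),\qquad\lambda_i:=\pm\bigl(\tfrac a2-(c_1,C_i)\bigr)\quad(1\le i\le8),
\]
with the minus sign for $i=8$ only. This identifies $H^2(X,\Z)$ with the set of $(a,d,\lambda)$ such that $a,d\in\Z$, $\lambda\in(\Z+\frac a2)^8$ and $\sum\lambda_i\equiv d\pmod 2$. We have $(c_1^2)=ad-\lambda^2$ and $f=(2,0,0)$. In particular $\lambda$ identifies $f^\perp/\Z f$ with $E_8$. For $r>0$ we put $\Delta:=(c_1^2)/2r-\ch_2$. By Riemann--Roch,
\[
\chi(\gamma,\gamma)=r^2-2r\Delta,\qquad\chi(\gamma_1,\gamma_2)-\chi(\gamma_2,\gamma_1)=r_1d_2-r_2d_1 .
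\]

Let $P$ be the virtual Poincar\'e series, which equals $\sum b_iy^i$ on smooth projective varieties. For a stack $\M$ of sheaves of class $\gamma$, put $\langle\M\rangle:=y^{\chi(\gamma,\gamma)}P(\M)\in\Q((y^{-1}))$. The \emph{series} of a family of sheaves is $1+\sum_{\gamma\neq0}\langle\M(\gamma)\rangle t^\gamma$, where $\M(\gamma)$ is the stack of its members of class $\gamma$ and
\[
t^{\gamma_1}t^{\gamma_2}=y^{r_1d_2-r_2d_1}t^{\gamma_1+\gamma_2}.
\]
Let $E_1,E_2$ be pure sheaves of positive dimension with $\Hom(E_1,E_2)=0$. Since $E_2(-f)$ embeds in $E_2$, Serre duality gives $\Ext^2(E_2,E_1)=0$. So the extensions $0\to E_1\to E\to E_2\to0$ are counted with weight $y^{-2\chi(E_2,E_1)}$. Consequently a Harder--Narasimhan (HN) filtration factors the series of a family into the series of its graded pieces, with subsheaves on the left [J]. We use this throughout.

For $0\le s<\infty$, a torsion free sheaf is called \emph{$s$-semi-stable} if it is semi-stable for the slope $(a+sd)/r$. We also use the lexicographic slopes $((a+sd)/r,\pm d/r)$ and $(d/r,a/r)$, labelled $s\pm$ and $\infty$; the label $0-$ is not used. The stacks of semi-stable sheaves are denoted by $\M_s(\gamma)$, $\M_{s\pm}(\gamma)$, $\M_\infty(\gamma)$.

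\begin{lem}\label{lem:walls}
Given $c$, there is a finite subset of $\Q_{>0}$ outside which $\M_s(\gamma)$ is locally constant in $s>0$, for all $\gamma$ with $r,\Delta\le c$. The stacks $\M_{s\pm}(\gamma)$ and $\M_\infty(\gamma)$ coincide with those of the adjacent chambers.
\end{lem}

\begin{proof}
We use the usual description of walls ([Y2], [HL, 4.C]). If a sheaf ceases to be semi-stable at $s$, it is an extension of two $s$-semi-stable sheaves such that $\xi=r_2c_1(\gamma_1)-r_1c_1(\gamma_2)$ satisfies $(\xi,g)=-s(\xi,f)\ne0$. Bogomolov's inequality $\Delta(\gamma_i)\ge0$ gives
\[
|(\xi,g)(\xi,f)|\le-(\xi^2)\le2rr_1r_2\Delta .
\]
This leaves finitely many $s$. The second assertion follows, since $a$ and $d$ are bounded above on the subsheaves of a given sheaf.
\end{proof}

In particular, all these stacks except $\M_0(\gamma)$ are smooth of finite type and of dimension $-\chi(\gamma,\gamma)$, and they are empty unless $\Delta\ge0$.

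The polarization which defines $M(\gamma)$ is $J=g+sf+J'$, where $s\gg0$ and $J'\in H^2(X,\mathbb R)$ is generic and very small. We need the theorem of Manschot and Mozgovoy [MM, Thm.~1.1]: if $J$ is generic and $(J,K_X)<0$, the series of Gieseker semi-stable sheaves with a fixed reduced Hilbert polynomial is $\exp\sum\Om(\gamma)t^\gamma$, with $\Om$ as in \eqref{eq:cover}. (Their $y$ is our $-y$. As in [MR], a class without stable sheaves contributes zero.)

A sheaf of class $\gamma$ is $\infty$-semi-stable if and only if all its Gieseker HN factors have the same $(d/r,a/r)$. The corresponding monomials commute. Hence, for $\delta,\mu\in\Q$,
\begin{equation}\label{eq:log}
1+\sum_{d=\delta r,\ a=\mu r}\langle\M_\infty(\gamma)\rangle t^\gamma=\exp\sum_{d=\delta r,\ a=\mu r}\Om(\gamma)t^\gamma .
\end{equation}
This also shows that $\Om(\gamma)$ and $I_\gamma$ are independent of $J'$, and invariant under twists by line bundles.

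\subsection{Poincar\'e series for the ruling}
A sheaf is $0$-semi-stable if and only if it restricts to $\cO(n)^{\oplus r}$ on a general fiber of the ruling, for some $n\in\Z$. Then $a=nr$.

\begin{lem}\label{lem:ruled}
For fixed $r$, $d$ and $a=nr$,
\[
\sum_{\lambda,\Delta}\langle\M_0(\gamma)\rangle\,q^{\Delta+\lambda^2/2r-r/2}e(\lambda\cdot m)
=h_{r,n\tau/2}+(-1)^dh_{r,(n\tau+1)/2}.
\]
\end{lem}

\begin{proof}
We quote two formulas. On $\Sigma_1$, for fixed $c_1$ with $(c_1,g)=0$, Mozgovoy's theorem [Mo, Thm.~1.1] reads
\[
\sum_\Delta\langle\M_0\rangle q^{\Delta-r/6}=\frac{\eta^{2r-3}}{\vartheta(rz)\prod_{k<r}\vartheta(kz)^2}.
\]
By the blow-up formula ([Y2], [Mo]), blowing up a point and adding $l$ times the exceptional curve to $c_1$ multiplies $\sum_\Delta\langle\M_0\rangle q^\Delta$ by
\[
q^{r/24-l^2/2r}\,\eta^{-r}\sum_{n_1+\dots+n_r=l}q^{\sum n_k^2/2}\,e\Bigl(\sum_k(\tfrac{r+1}2-k)n_kz\Bigr).
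\]
This factor is even in $l$. So for $n=0$ the left side of the lemma is
\[
\frac{\eta^{-6r-3}}{\vartheta(rz)\prod_{k<r}\vartheta(kz)^2}\sum_{(n_{ik})}q^{\sum n_{ik}^2/2}\,e\Bigl(\sum_{i,k}n_{ik}\bigl(m_i+(\tfrac{r+1}2-k)z\bigr)\Bigr),
\]
summed over integer $8\times r$ matrices with $\sum n_{ik}\equiv d\pmod2$; the row sums are the $\lambda_i$. Twisting by $\cO(nC_0)$ gives the same formula for any $n$, with $n_{ik}\in\Z+\frac n2$. Inserting $\frac12(1+(-1)^{d+\sum n_{ik}})$ to impose the congruence, we obtain the right side.
\end{proof}

\subsection{Fourier--Mukai transforms}
Let $\mathsf L(E):=E(C_1)$ and $\mathsf T(E):=\operatorname{Cone}(\pi^*R\pi_*E\to E)$. Up to twists and a shift, $\mathsf T$ is the relative Fourier--Mukai transform, so it is an autoequivalence of $D^b(X)$ [Br]. These functors commute with $\otimes\,\cO(f)$. They send $(r,d)$ to $(r,r+d)$ and $(r-d,d)$, and $\mathsf T$ preserves $\lambda$.

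A \emph{fiber sheaf} is a sheaf $A$ supported on finitely many fibers of $\pi$. Its phase $\phi\in(0,1]$ is defined by $\pi\phi=\arg(-\chi(A)+ia(A)/2)$. Let $\cP(\phi)$ be the category of semi-stable fiber sheaves of phase $\phi$, and put $\cP(\phi+1)=\cP(\phi)[1]$. On each fiber, $\mathsf L$ and $\mathsf T$ are spherical twists. By [BK, sect.~4] they preserve semi-stability, also on singular fibers, and act on phases by increasing bijections which commute with $\phi\mapsto\phi+1$. A stable fiber sheaf lives on one reduced fiber. So a word $\Phi$ in $\mathsf L^{\pm1},\mathsf T^{\pm1}$ and shifts satisfies $\Phi\cP(\phi)=\cP(\Phi(\phi))$ for such a bijection $\phi\mapsto\Phi(\phi)$.

The idea of passing to one-dimensional sheaves in the next proof is that of [MNVW] and [Y3].

\begin{prop}\label{prop:FM}
Let $\Psi$ be a word in $\mathsf L^{\pm1},\mathsf T^{\pm1}$. If $\gamma$ and $\Psi\gamma$ have positive rank, then $\Om(\Psi\gamma)=\Om(\gamma)$ and $I_{\Psi\gamma}=I_\gamma$.
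\end{prop}

\begin{proof}
{\it Step 1.} Let $\ell$ be a real linear form on classes of rank $0$, positive on the class of a point. A torsion sheaf $F$ is \emph{$\ell$-semi-stable} if $\ell(F)=0$ and $\ell\le0$ on its subsheaves. If $\ell(\beta)=0$, let $\Om_\ell(\beta)$ be the coefficient of $t^\beta$ in the logarithm of the series of these sheaves. We claim that it does not depend on $\ell$.

Only classes for which $c_1$ and $c_1(\beta)-c_1$ are effective matter, and these $c_1$ form a finite set. Let $\ell'$ be close to $\ell$, with $\ell'(\beta)=0$. On the relevant classes, $\ell'$ is small where $\ell=0$. Elsewhere it has the sign of $\ell$ and is bounded away from $0$. So a sheaf is $\ell$-semi-stable if and only if all its HN factors for the slope $\ell'/(c_1,f+g)$ have $\ell=0$. Monomials of rank $0$ commute, so taking logarithms gives $\Om_\ell(\beta)=\Om_{\ell'}(\beta)$. The claim follows because the admissible $\ell$ form a convex set. We write $\Om(\beta)$ for the common value.

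{\it Step 2.} Let $\delta=d/r$ and $\mu=a/r$ be the slopes of $\gamma$, and let $\phi_0\in(0,1)$ be the phase corresponding to $\delta$. Let $\Phi$ be any word with $r(\Phi\gamma)=0<d(\Phi\gamma)$. After an even shift, $\Phi(\phi_0)=1$. Then $\phi_1:=\Phi(0)$ lies in $(0,1)$.

Let $\mathcal C$ be the category of torsion free sheaves which are semi-stable of slope $\delta$ on the generic fiber. An object $E$ of $D^b(X)$ lies in $\mathcal C$ if and only if its generic fiber is such a bundle and
\[
\Hom(\cP(\phi),E)=0\quad(\phi>0),\qquad\Hom(E,\cP(\phi))=0\quad(\phi\le0).
\]
Indeed, the sheaves $H^i(E)$ for $i\ne0$ and the torsion of $H^0(E)$ are then fiber sheaves, and the two conditions say that they vanish. The same reasoning shows that $\Phi\mathcal C$ consists of the torsion sheaves $F$ with
\begin{equation}\label{eq:window}
\Hom(\cP(\phi),F)=0\quad(\phi>\phi_1),\qquad\Hom(F,\cP(\phi))=0\quad(\phi\le\phi_1).
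\end{equation}

Put $\ell:=(a-\mu r)\circ\Phi^{-1}$. For $0<\phi\le1$, the sign of $\ell$ on $\cP(\phi)$ is that of $\phi-\phi_1$. Let $E\in\mathcal C$ have $a=\mu r$, and put $F=\Phi E$. Then $E$ is $\infty$-semi-stable if and only if $\ell(F')\le0$ whenever $F'\subset F$ and $F',F/F'\in\Phi\mathcal C$. This is equivalent to the $\ell$-semi-stability of $F$. To see this, take $F'$ minimal among the subsheaves which maximize $\ell$. Then $\ell>0$ on nonzero quotients of $F'$, and $\ell\le0$ on subsheaves of $F/F'$. Hence both $F'$ and $F/F'$ satisfy \eqref{eq:window}.

{\it Step 3.} The $\ell$-semi-stable sheaves form an abelian category of finite length, whose fiber sheaves form the Serre subcategory $\cP(\phi_1)$. Every object has a maximal quotient in $\cP(\phi_1)$, and the kernel satisfies \eqref{eq:window}. So the series of $\ell$-semi-stable sheaves is the transform of \eqref{eq:log} times the series of $\cP(\phi_1)$. The latter involves only classes with $d=0$. Taking logarithms, we get $\Om(\gamma)=\Om(\Phi\gamma)$.

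The word $\Phi\Psi^{-1}$ is admissible for $\Psi\gamma$, so also $\Om(\Psi\gamma)=\Om(\Phi\gamma)$. The assertion on $I_\gamma$ follows from \eqref{eq:cover} by induction on the divisibility of $\gamma$.
\end{proof}

\section{Computation of $\widetilde W$}

\subsection{Wall-crossing from $g$ to $f$}
We fix $\delta\in\Q$ and put $\bar d:=d-\delta r$. We use the slope $\mu_s:=(a+s\bar d)/r$, which defines $s$-semi-stability. For $n\in\Z$, the function
\[
\nu_n:=-\ch_2+\frac{\delta a+n\bar d}2=\Delta+\frac{\lambda^2-(a-nr)\bar d}{2r}
\]
is additive. Let $\mathcal A_n$ be the ring of series, supported at $0$ and in positive rank, which have finitely many terms with $r,\nu_n\le c$ for each $c$. For a bounded interval $I$ and $s>0$, let $M_sI$ be the series of torsion free sheaves whose HN slopes for $\mu_s$ all lie in $I$. We have
\begin{equation}\label{eq:nu}
\nu_n=\Delta+\frac{\lambda^2+s\bar d^{\,2}}{2r}+\frac{(n-\mu_s)\bar d}2,
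\end{equation}
and $\Delta\ge0$ on semi-stable sheaves. Hence $M_sI$ lies in every $\mathcal A_n$.

Let $A_n$ be the series of $0$-semi-stable sheaves with $a=nr$. Let $B_n^+$ and $B_n^-$ be the series of those whose HN factors for $0+$ all have $\bar d>0$ and $\bar d\le0$, respectively. Then $A_n=B_n^+B_n^-$, with coefficients converging in $\Q((y^{-1}))$. On these HN factors $\nu_n=\Delta+\lambda^2/2r\ge0$. Finally, put
\[
\Gamma_n:=\exp\sum_{\bar d=0,\ n<a/r\le n+1}\Om(\gamma)t^\gamma .
\]

\begin{prop}\label{prop:wall}
There are series $S_n\in\mathcal A_n$, with constant term $1$ and supported in $\nu_n\ge0$, such that $S_{n+2}$ is the twist of $S_n$ by $\cO(f)$ and
\[
B_n^+S_n=(B_{n+1}^-)^{-1}S_{n+1}\Gamma_n .
\]
\end{prop}

\begin{proof}
{\it Step 1.} The HN filtrations for $s\pm$ give two factorizations
\[
M_s\{n\}=U_{n,s}^+L_{n,s}^+=U_{n,s}^-L_{n,s}^-,
\]
where $U^\pm$ collects the factors with $\pm\bar d>0$ and $L^\pm$ the others. Put
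\[
R_{n,s}:=(U_{n,s}^-)^{-1}U_{n,s}^+=L_{n,s}^-(L_{n,s}^+)^{-1},\qquad S_n(s):=\prod_{s'>s}R_{n,s'},
\]
with $s'$ increasing from left to right. The factors of $U^\pm_{n,s}$ have $a-nr=-s\bar d\ne0$ and
\[
\nu_n=\Delta+(\lambda^2+|a-nr|\,|\bar d|)/2r .
\]
For all $s$ together, only finitely many such classes have $r,\nu_n\le c$. So $S_n:=S_n(0)$ converges in $\mathcal A_n$ and is supported in $\nu_n\geq0$. The construction commutes with the twist by $\cO(f)$. For $s>0$, \eqref{eq:nu} shows that $S_n(s)$ lies in every $\mathcal A_k$.

{\it Step 2.} We claim that, for irrational $s>0$,
\begin{equation}\label{eq:conj}
S_{n+1}(s)^{-1}\,M_s(n,n+1]\,S_n(s)=\Gamma_n .
\end{equation}
Fix $s_0>0$. By \eqref{eq:nu}, finitely many classes contribute to a given coefficient of the left side as $s$ ranges over $[s_0,\infty)$. By Lemma \ref{lem:walls}, this coefficient is a step function of $s$ with finitely many steps. The one-sided limits of $M_{s'}(n,n+1]$ at $s$ are
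\[
M^\pm=L^\pm_{n+1,s}\,M_s(n,n+1)\,U^\pm_{n,s}.
\]
Thus $M^-R_{n,s}=R_{n+1,s}M^+$, and the step function has no jumps. For $s\gg0$ only classes with $\bar d=0$ contribute, and \eqref{eq:conj} follows from \eqref{eq:log}. We rewrite it as
\begin{equation}\label{eq:half}
M_s(n,n+\tfrac12]\,S_n(s)=M_s(n+\tfrac12,n+1]^{-1}\,S_{n+1}(s)\,\Gamma_n .
\end{equation}

{\it Step 3.} We let $s\to0$. Let $E$ be $s$-semi-stable with $|\mu_s(E)-n|\le\frac12$. The HN slopes of $E$ for $\mu_0$ are integers. Let $F_k\subset E$ be the part with slopes $\ge k$. Summation by parts gives
\[
\nu_n(E)=\sum_k\nu_k(F_k/F_{k+1})-\frac12\sum_{k>n}\bar d(F_k)+\frac12\sum_{k\le n}\bar d(E/F_k).
\]
The first sum is nonnegative. If $k>n$ and $F_k\ne0$, then $\mu_0(F_k)\ge n+1$ and $\mu_s(F_k)\le n+\frac12$, so $\bar d(F_k)\le-1/2s$. Similarly $\bar d(E/F_k)\ge1/2s$ if $k\le n$ and $F_k\ne E$. Therefore either $E$ is $0$-semi-stable with $a=nr$, or $\nu_n(E)\ge1/4s$.

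Now discard the classes with $r>c$ or $\nu_n>c$. This is compatible with products, since $\nu_n\ge0$ on all classes involved. For small $s$, the estimate above and Lemma \ref{lem:walls} show that $M_s(n,n+\frac12]$ and $M_s(n-\frac12,n]$ are obtained from $B_n^+$ and $B_n^-$ by keeping only the HN factors with $\bar d/r\in(-1/2s,1/2s]$. Also $S_n(s)=S_n$ and $\Gamma_{n-1}$ are then finite sums. We apply this with $n$ on the left of \eqref{eq:half} and with $n+1$ on the right. Every coefficient stabilizes, and the limit is the required identity.
\end{proof}

\subsection{Computation of the generating series}

\begin{prop}\label{prop:main}
For $\kappa=(\delta,v)$ we have
\begin{equation}\label{eq:main}
W^\kappa=\sum_\gamma\Om(\gamma)\,Q^rv^aq^{(\lambda^2-\chi(\gamma,\gamma))/2r}e(\lambda\cdot m),
\end{equation}
where $\gamma$ runs over the classes with $r>0$, $N\mid r$ and $d=\delta r$, modulo $\otimes\,\cO(f)$. In particular $\widetilde W=W$.
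\end{prop}

\begin{proof}
We let the monomials act on formal Fourier series in $x$ by
\[
(t^\gamma\varphi)(x):=Q^rv^aq^{\nu_0-r/2}e(\lambda\cdot m)\,e\bigl(\bar d(x+\tfrac{rz}2)\bigr)\varphi(x+rz).
\]
This respects the product. Put $Y_n:=(B_n^-)^{-1}S_n$.

{\it Step 1: convergence.} For classes $\gamma_1,\dots,\gamma_k$ of total rank $r$, put $D_i=\bar d_i+\dots+\bar d_k$. The exponent of $y$ in $t^{\gamma_1}\cdots t^{\gamma_k}$ is
\begin{equation}\label{eq:exp}
\sum_{i=2}^k(r_{i-1}+r_i)D_i-(r-r_1)D_1 .
\end{equation}
Expand $B_n^+B_n^-(B_n^-)^{-1}S_n$ into such products, where each $\gamma_i$ is the class of a $(0+)$-semi-stable sheaf, except that $\gamma_k$ may come from $S_n$. Fix the total values of $r$, $\nu_n$ and $\bar d$. The coefficients of the factors have bounded degree in $y$, because $\deg\langle\M_{0+}(\gamma)\rangle\le2r\Delta$. Apart from the last factor, which ranges over a finite set if it comes from $S_n$, the factors with $\bar d>0$ come first. So all $D_i$ are bounded above. By \eqref{eq:exp}, only finitely many terms contribute to each power of $y$. We may therefore rearrange the sum, and Proposition \ref{prop:wall} gives
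\begin{equation}\label{eq:transfer}
A_nY_n=B_n^+S_n=Y_{n+1}\Gamma_n .
\end{equation}
In the same way, $Y_n\cdot1$ can be evaluated at $x=\omega+jz/2$ when $\omega=\frac12(n\tau+b)$ and $j\ge1$. Indeed, the exponent of $q$ becomes $\nu_n-r/2$, and the last term of \eqref{eq:exp} is replaced by $+(j+r_1)D_1$.

{\it Step 2: periodicity.} Put $\psi^0:=Y_0\cdot1$, $\psi^1:=A_0\psi^0$ and $\psi^2:=A_1\psi^1$. The coefficient of $Q^r$ in each of them involves only frequencies in $\Z-\delta r$. By \eqref{eq:transfer}, $\psi^1=Y_1\Gamma_0\cdot1$ and $\psi^2=Y_2\Gamma_1\Gamma_0\cdot1$. The twist by $\cO(f)$ adds $2r$ to $a$ and $-\bar d$ to $\nu_0$. Hence
\begin{equation}\label{eq:period}
\psi^2(x,Q)=e^{w}\,\psi^0(x-\tau,v^2Q),\qquad e^w:=\Gamma_1\Gamma_0\cdot1 .
\end{equation}
The series $w=\sum w_rQ^r$ involves only $r$ with $\delta r\in\Z$, and $[w]_N$ is the right side of \eqref{eq:main}. We multiply all $\psi^n$ by
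\[
\exp\sum_{N\nmid r,\ \delta r\in\Z}\frac{w_rQ^r}{v^{2r}-1}.
\]
This replaces $w$ by $[w]_N$ in the first equation of \eqref{eq:period}, and from now on $w$ denotes $[w]_N$. After a further multiplication by a series in $Q^N$, the zeroth Fourier coefficient $c_0$ of $\psi^0$ satisfies $[c_0]_N=1$.

{\it Step 3: the equations.} For $p=(j,\omega)$ with $\omega=\frac12(n\tau+b)\in\Pi$, write $n(p)=n$ and set
\[
b_p:=h_p\,(\kappa(\omega)Q)^j\,\psi^{n(p)}(x_p^+).
\]
By Lemma \ref{lem:ruled}, for $n=0,1$,
\begin{align*}
\psi^{n+1}-\psi^n&=\sum_{n(p)=n}h_p\,(\kappa(\omega)Q)^j\sum_{d\in\Z-\delta j}e\bigl(d(x-x_p^-)\bigr)\,\psi^n(x+jz)\\
&=\sum_{n(p)=n}\mathcal E(x-x_p^-)\,b_p ,
\end{align*}
where $\mathcal E(x)$ multiplies $Q^r$ by $\sum_{d\in\Z-\delta r}e(dx)$. We add the two identities, use \eqref{eq:period}, and compare Fourier coefficients. The terms with $d=0$ and $N\mid r$ give $e^w=1+\sum[b_p]_N$. The other terms give
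\[
\psi^0=1+\sum_p\mathcal K(x-x_p^-)\,b_p ,
\]
where $\mathcal K$ is formed with $w$ and expanded as in \eqref{eq:kron}. The same formula holds for $\psi^1$, with $\mathcal K+\mathcal E$ in the terms with $n(p)=0$. But $\mathcal K+\mathcal E$ is the expansion of $\mathcal K$ in the upper strip.

Now substitute $x=x_p^+$ in $\psi^{n(p)}$. Since $|y|>1$ means $\im z<0$, the point $x_p^+-x_{p'}^-$ lies in the upper strip if $n(p)=1$ and $n(p')=0$, and in the lower strip otherwise. So each Kronecker function is evaluated through the series valid at that point. Thus $(b_p)$ and $w$ satisfy the expansion of \eqref{eq:system}. This system has a unique solution, so $w=W^\kappa$.
\end{proof}

\subsection{Dependence on $c_1$}
The series $\widetilde W$ adds up the classes $c_1,c_1+f,\dots,c_1+(r-1)f$. We now separate them. For Euler characteristics in rank 2, the next result is contained in [Y1]. It is an analogue of the $\chi$-independence theorem of Maulik and Shen [MS] for toric del Pezzo surfaces, though the proof is different.

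\begin{prop}\label{prop:indep}
If $d=0$, then $I_\gamma(-y)=(-1)^{r-1}I_\gamma(y)$, and $I_\gamma$ depends only on $\beta=(r,\lambda,n)$, where $n=-\ch_2$.
\end{prop}

\begin{proof}
Modulo $\otimes\,\cO(f)$ there are $r$ classes with given $\beta$. They are distinguished by $a\bmod2r$, whose parity is fixed. For $v^{2r}=1$, let $\Om_\beta(v,y)$ and $I_\beta(v,y)$ be the sums of $v^a\Om(\gamma)$ and $v^aI_\gamma$ over these classes. Then
\begin{equation}\label{eq:coverv}
\Om_\beta(v,y)=\sum_{k\mid\beta}\frac{I_{\beta/k}(v^k,y_k)}{k\,(y_k-y_k^{-1})}.
\end{equation}
By Lemma \ref{lem:closed} and Proposition \ref{prop:main}, $\Om_\beta(1,-y)=(-1)^r\Om_\beta(1,y)$. By induction on $r$, the terms with $k>1$ have this parity too, so $I_\beta(1,y)$ has parity $r-1$. The $I_\gamma$ have nonnegative coefficients, so each of them has this parity.

Let $N>1$. The functor $\mathsf T^{N-1}$ maps the classes with $(r,d)=(Nk,k)$ bijectively to those with $(r,d)=(k,k)$. It preserves $\lambda$ and $\chi(\gamma,\gamma)$. By Propositions \ref{prop:FM} and \ref{prop:main},
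\[
W^{(1/N,1)}(Q;\tau,z,m)=W^{(1,1)}(Q^N;\tau/N,z,m).
\]
We apply Lemma \ref{lem:S} to both sides. The characters become $(0,v)$ and $(0,-1)$, where $v=e(1/2N)$. If $Q'$ is the new variable on the left, the new variable on the right is $-(-Q')^N$. Renaming the variables, we obtain
\[
W^{(0,v)}(Q;\tau,z,m)=\frac1NW^{(0,-1)}\bigl(-(-Q)^N;N\tau,Nz,Nm\bigr).
\]
Let $N\mid r$. By the parity just proved, this says that
\[
\Om_\beta(v,y)=\tfrac1N\,\Om_{\beta/N}(v^N,y_N),
\]
where the right side is $0$ if $N\nmid\beta$. The right side is exactly the sum of the terms of \eqref{eq:coverv} with $N\mid k$. By induction on $r$, the other terms with $k>1$ vanish, because $v^{2k}\ne1$. Hence $I_\beta(v,y)=0$.

Number the $r$ classes as $\gamma_l$, with $a=a_0+2l$. We have shown that $\sum_{l=0}^{r-1}I_{\gamma_l}T^l\in\Z[y^{\pm1}][T]$ vanishes at $T=e(1/N)$ for every divisor $N>1$ of $r$. So it is divisible by $1+T+\dots+T^{r-1}$, and the $I_{\gamma_l}$ are all equal.
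\end{proof}

\subsection{Main results}

\begin{thm}\label{thm:1}
\begin{enumerate}
\item If $(c_1,f)=0$, then $I_\gamma=I_{r,\lambda,n}$ depends only on $r$, $\lambda\in E_8$ and $n=-\ch_2$. An arbitrary class $\gamma$ of positive rank is carried by a word in $\mathsf L^{\pm1},\mathsf T^{\pm1}$ to a class $\gamma'$ of rank $\gcd(r,(c_1,f))$ with $(c_1',f)=0$, and $I_\gamma=I_{\gamma'}$.
\item We have
\[
\widetilde W=\sum_{r,\lambda,n}\ \sum_{k\mid(r,\lambda,n)}(-1)^{r-r/k}\,\frac r{k^2}\,
\frac{I_{r/k,\lambda/k,n/k}(y^k)}{y^k-y^{-k}}\,Q^rq^{n-r/2}e(\lambda\cdot m),
\]
and this is the unique series without constant term such that
\[
\sum_{k\ge0}G_k\,Q^k\,\vartheta\bigl(kz-\widetilde W/2\pi i\bigr)=0 .
\]
\item $e^{\widetilde W}$ is the multiplier under $x\mapsto x+\tau$ of the formal $1$-periodic Floquet eigenfunction of van Diejen's operator $\mathcal D$, in the sense of Lemma \ref{lem:vD}.
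\end{enumerate}
\end{thm}

\begin{proof}
The actions of $\mathsf L$ and $\mathsf T$ on $(r,d)$ generate $SL_2(\Z)$. So (1) follows from Propositions \ref{prop:indep} and \ref{prop:FM}. The first formula of (2) is \eqref{eq:coverv} at $v=1$, combined with Proposition \ref{prop:indep}. The rest follows from Proposition \ref{prop:main} and Lemmas \ref{lem:closed} and \ref{lem:vD}.
\end{proof}

For example, with $\Theta_{E_8}=\sum_{\lambda\in E_8}q^{\lambda^2/2}e(\lambda\cdot m)$,
\[
\widetilde W_1=\frac{\Theta_{E_8}}{\eta^9\vartheta(z)},\qquad
\widetilde W_2=\frac{\vartheta(2z)}{\eta^3}\,G_2-E_1(z)\,\widetilde W_1^2 .
\]

\begin{thm}\label{thm:2}
\begin{enumerate}
\item Define $W^\circ=\sum W^\circ_rQ^r$ by $\widetilde W(Q)=W^\circ\bigl(Qe^{-E_1(z)\widetilde W(Q)}\bigr)$. Then $(\eta^9\vartheta(z))^rW_r^\circ$ is a meromorphic Jacobi form for $SL_2(\Z)$ of weight $5r-1$, of index $0$ in $z$ and of index $r$ in $m$. Its poles lie at torsion values of $z$. Each $\widetilde W_r$ is a polynomial in $E_1(z)$ and the $W^\circ_k$, and
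\[
\frac{\partial\widetilde W_r}{\partial E_1}=-\frac r2\sum_{k=1}^{r-1}\widetilde W_k\widetilde W_{r-k}.
\]
\item The functions $\widetilde Z_r$ satisfy {\rm(E1)--(E3)}. Hence $\widetilde Z_r=Z_r$ for every $r\ge1$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Under $(\tau,z)\mapsto(-1/\tau,z/\tau)$, the function $E_1(z)$ becomes $\tau E_1(z)+z$. So the substitution in Lemma \ref{lem:S} multiplies $Qe^{-E_1\widetilde W}$ by $u^{-1}$. This gives
\[
W^\circ_r(-1/\tau,z/\tau,m/\tau)=\tau^{-1}u^r\,W_r^\circ(\tau,z,m).
\]
Both $\widetilde W_r$ and $W_r^\circ$ are invariant under $m\mapsto m+E_8$, and are multiplied by $(-1)^r$ under $\tau\mapsto\tau+1$ and under $z\mapsto z+1$. These substitutions generate the Jacobi group, which proves the transformation law. The position of the poles is visible in \eqref{eq:closed} and \eqref{eq:G}. Differentiating the definition of $W^\circ$ gives $\partial\widetilde W/\partial E_1=-\widetilde W\,Q\,\partial\widetilde W/\partial Q$, which is the last assertion.

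(2) By \eqref{eq:cover}, each coefficient of the $q$-expansion of $\widetilde W_r$ has at most a simple pole at $z=0$. By \eqref{eq:closed}, this expansion converges uniformly on a small circle around $z=0$ when $\im\tau\gg0$. So $\widetilde W_r$ itself has at most a simple pole there, and
\[
\mathcal Z(Q):=\lim_{z\to0}2\pi iz\,\widetilde W=\sum_r(-1)^{r-1}r\widetilde Z_rQ^r
\]
has coefficients holomorphic in $(\tau,m)$. Lemma \ref{lem:S} becomes
\[
\mathcal Z\bigl(u^{-1}Qe^{\mathcal Z/2\pi i\tau};-1/\tau,m/\tau\bigr)=\tau^{-2}\mathcal Z,\qquad u=-e(m^2/2\tau).
\]
Define $\mathcal Z^\circ$ by $\mathcal Z(Q)=\mathcal Z^\circ(Qe^{-E_2\mathcal Z/12})$. Since $E_2(-1/\tau)=\tau^2E_2+12\tau/2\pi i$, the argument of (1) shows that $\eta^{12r}\mathcal Z^\circ_r$ transforms as a Jacobi form of weight $6r-2$ and index $r$. It has no negative powers of $q$, because $n=\Delta+\lambda^2/2r\ge0$. This proves (E1). Differentiation gives $\partial\mathcal Z/\partial E_2=-\frac1{12}\mathcal Z\,Q\,\partial\mathcal Z/\partial Q$, which is (E2).

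For (E3), let $E$ be stable with $d=0$ and $n<r$. Choose $k\in\Z$ so that the reduced Hilbert polynomials satisfy $p(\cO(kf))\ge p(E)>p(\cO((k-1)f))$. Then
\[
\Ext^2(\cO(kf),E)=\Hom(E,\cO((k-1)f))^\vee=0,\qquad\chi(\cO(kf),E)=r-n>0 .
\]
So there is a nonzero map $\cO(kf)\to E$, and it is an isomorphism by stability. Thus the only nonzero $I_{r,\lambda,n}$ with $n<r$ is $I_{1,0,0}=1$, and Theorem \ref{thm:1}(2) gives (E3).

We recall why (E1)--(E3) have at most one solution. At the first $r$ where two solutions differ, the difference is free of $E_2$. So it transforms with weight $-2$ and index $r$, and it is $O(q^{r/2})$. The covering radius of $E_8$ is $1$, so every coset of $rE_8$ contains a vector with $\lambda^2/2r\le r/2$. Hence the coefficients in the theta decomposition of the difference form a vector valued modular form of weight $-6$ which is holomorphic at infinity. It must vanish.
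\end{proof}

\begin{rem}
For $r=2$, the coefficients in the theta decomposition of $-\widetilde Z_2$ are the functions $\widetilde Z_0,\widetilde Z_{even},\widetilde Z_{odd}$ of [Y1], and Theorem \ref{thm:2}(2) is the main theorem of that paper. The correction $-1/(4\eta(2\tau)^{12})$ attached there to the singular spaces is the term $k=2$ of \eqref{eq:cover}.
\end{rem}

\end{document}
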